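\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\Arf}{\operatorname{Arf}}
\newcommand{\qq}{\mathfrak{q}}
\renewcommand{\setminus}{\smallsetminus}

\begin{document}

\title{Cobordant non-isotopic algebraic knots in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the 1970s, Durfee asked if cobordant algebraic knots must be isotopic. The answer is yes for plane curve singularities and no for hypersurfaces of complex dimension at least three. We settle the remaining case of surface singularities. A cobordism class contains only finitely many isotopy classes of algebraic $3$-knots, but it can contain arbitrarily many.
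\end{abstract}

\maketitle

\section{Introduction}

A holomorphic germ $f\colon(\C^{n+1},0)\to(\C,0)$ with an isolated critical point cuts out an oriented submanifold $K_f=f^{-1}(0)\cap S^{2n+1}$ of a small sphere, called an \emph{algebraic $(2n-1)$-knot}~\cite{Milnor}. Two such knots $K_0$ and $K_1$ are \emph{cobordant} if $-K_0\times\{0\}\sqcup K_1\times\{1\}$ bounds an oriented smooth submanifold of $S^{2n+1}\times[0,1]$ that is diffeomorphic to $K_0\times[0,1]$. The following question goes back to Durfee's work of the mid-1970s~\cite{DurfeeFibered,DurfeeInvariants}; see~\cite{BSsurvey} for its history.

\begin{question}[Durfee]\label{q:Durfee}
Are cobordant algebraic knots isotopic?
\end{question}

\noindent For $n=1$, L\^e showed that the answer is yes~\cite{Le}. For every $n\geq3$, Du Bois and Michel showed in 1993 that it is no~\cite{DuBoisMichel}. To the best of our knowledge, the case $n=2$ has remained open. It concerns singularities of complex surfaces, whose knots are $3$-manifolds in $S^5$.

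We answer Question~\ref{q:Durfee} for $n=2$.

\subsection{Statement of the results}

By a \emph{Zariski sextic} we mean an irreducible form $Q(x,y,z)$ of degree six whose curve has six ordinary cusps, has no other singularities, and is transverse to the line $z=0$. Set $\delta(Q)=1$ if the cusps lie on a conic, and $\delta(Q)=0$ otherwise. Both values occur~\cite{Zariski29,Zariski37,Oka}. Here is the main theorem.

\begin{theorem}\label{thm:Main}
Cobordant algebraic $3$-knots need not be isotopic.
\begin{enumerate}
\item If $Q$ and $Q'$ are Zariski sextics with $\delta(Q)\neq\delta(Q')$, then the knots of $Q+z^7$ and $Q'+z^7$ are cobordant, but their complements are not homotopy equivalent.
\item For every $k\geq1$, there are $k+1$ pairwise cobordant algebraic $3$-knots, no two of which have homotopy equivalent complements.
\end{enumerate}
\end{theorem}

The cobordism in the first item comes from a classification result. Write a germ as a sum of homogeneous forms $f=f_d+f_{d+1}+\cdots$ with $d\geq 2$ and $f_d\neq0$. We call the curve $\{f_d=0\}\subset\PP^2$ its \emph{tangent cone}. Following Luengo~\cite{Luengo}, $f$ is \emph{superisolated} if its tangent cone is reduced and $f_{d+1}$ vanishes at none of the singular points of this curve.

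\begin{theorem}\label{thm:Classification}
Let $f$ and $f'$ be superisolated singularities with irreducible tangent cones. The following are equivalent:
\begin{enumerate}
\item the knots $K_f$ and $K_{f'}$ are cobordant;
\item the oriented $3$-manifolds $K_f$ and $K_{f'}$ are diffeomorphic;
\item the tangent cones have the same degree, and there is a bijection between their singular points that matches equisingular germs.
\end{enumerate}
\end{theorem}

In the other direction, the finite families of Theorem~\ref{thm:Main} cannot be replaced by an infinite one.

\begin{theorem}\label{thm:Finite}
The Milnor number and the geometric genus of an isolated surface singularity in $\C^3$ depend only on the cobordism class of its knot. Each cobordism class contains only finitely many isotopy classes of algebraic $3$-knots.
\end{theorem}

\subsection{Context and comparison with Seifert form techniques}

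For $n\geq3$, cobordism of algebraic knots is governed by the Seifert form~\cite{BlanloeilMichel}, and the examples of Du Bois and Michel come from computations with the Seifert forms of suspensions of plane curves. Those examples are knotted spheres. For $n=2$, the knot of a singular point is never a sphere, and its oriented diffeomorphism type already determines the whole resolution graph~\cite{Neumann}. A counterexample must therefore consist of two embeddings of one and the same singularity link. Blanl\oe il and Saeki developed a Seifert form theory for a class of fibered $3$-knots~\cite{BS3knots}, and they obtained positive answers to Question~\ref{q:Durfee} for families of Brieskorn polynomials~\cite{BSBrieskorn}.

The closest earlier work is that of Artal Bartolo~\cite{ArtalMemoir}; see also~\cite[Theorem~3.4]{ALM}. He proved that the two singularities in Theorem~\ref{thm:Main}(1) have the same abstract link but monodromies with different Jordan forms. The pair, and the fact that it is not isotopic, are thus due to him. Our contribution to that item is the cobordism. Theorem~\ref{thm:Classification} may be compared with a result of Neumann and Pichon, who showed that outer Lipschitz geometry also fails to distinguish such pairs~\cite{NeumannPichon}.

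\subsection{Strategy and ingredients of the proof}

We build the cobordisms geometrically, without computing any Seifert form. We outline the argument for $f=Q+z^7$, with tangent cone $C$.

\subsubsection*{From knots in $S^5$ to surfaces in a $4$-manifold}
Away from the fibres over the cusps, $K_f$ is a small perturbation of the preimage of $C$ under the Hopf map $S^5\to\PP^2$. Near such a fibre, it is given by a model that depends only on the germ of $C$. The global position of the curve is therefore recorded by a single piece of the knot, of the form $\Sigma\times S^1\subset V\times S^1$. Here $V$ is a $4$-ball with six balls removed, and $\Sigma=C\cap V$.

\subsubsection*{Concordance of surfaces}
Since $V$ is simply connected and $\Sigma$ is connected, the way in which $\Sigma$ is knotted is invisible to concordance. This phenomenon goes back to Kervaire's proof that $2$-knots are slice~\cite{Kervaire}. It was extended to surfaces by Blanl\oe il--Saeki~\cite{BSsurfaces}, Sunukjian~\cite{Sunukjian} and Hellsten~\cite{Hellsten}. We multiply a concordance of surfaces by $S^1$ and glue the local models back in.

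\subsubsection*{Counting Jordan blocks}
For Theorem~\ref{thm:Main}(2), we construct singularities whose first blow-up has $k$ superisolated points, each with a Zariski sextic as tangent cone. The construction above is local, so the sextics can be exchanged one at a time without changing the cobordism class. On the other hand, each sextic whose cusps lie on a conic removes one Jordan block of size two, with eigenvalue $e^{2\pi i/6}$, from the monodromy.

\subsection{Assumptions and outlook}

Two comments on the scope of the results are in order.
\begin{enumerate}
\item In Theorem~\ref{thm:Classification}, irreducibility is what makes the surface $\Sigma$ connected. We do not classify superisolated singularities with reducible tangent cones.
\item The knots in Theorem~\ref{thm:Main} have positive first Betti number, because a Zariski sextic has genus four. We do not know whether cobordant algebraic $3$-knots that are rational homology spheres must be isotopic.
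\end{enumerate}

\subsection{Organisation}
Section~\ref{sec:Models} contains the transversality statements that we need. Section~\ref{sec:Jordan} constructs the examples and distinguishes their monodromies. Section~\ref{sec:Surfaces} treats concordance of surfaces. The three theorems are proved in Section~\ref{sec:Main}.

\subsection*{Conventions}
We work in the smooth category and round corners without comment. We set $I=[0,1]$ and $\zeta=e^{2\pi i/6}$. Balls in $\C^2$ are closed and round. A smooth complex-valued function is \emph{regular} on a subset of its domain if it is a submersion at each of its zeros in that subset. Its zero set is then oriented as a preimage. On a closed manifold, a smooth path of regular functions gives an isotopy of zero sets.

\section{Local models for algebraic $3$-knots}\label{sec:Models}

The purpose of this section is to describe $K_f$ in coordinates adapted to the blow-up of the origin. Subsection~\ref{sub:Gauge} replaces the round sphere by one on which $|z|$ is constant over a given part of $\PP^2$. Subsection~\ref{sub:Perturb} deals with the knot near a singular point of the tangent cone.

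\subsection{Changing the sphere}\label{sub:Gauge}

A \emph{gauge} is a smooth function $\nu\colon\C^3\setminus\{0\}\to(0,\infty)$ such that $\nu(ax)=|a|\nu(x)$ for all $a\in\C^*$. We identify $S_\nu:=\nu^{-1}(1)$ with $S^5$ by radial projection.

\begin{lemma}\label{lem:Gauge}
Let $f\colon(\C^3,0)\to(\C,0)$ have an isolated critical point, and let $\nu$ be a gauge. For all small $\eps>0$, the function $x\mapsto f(\eps x)$ on $S_\nu$ is regular, and its zero set is isotopic to $K_f$.
\end{lemma}

\begin{proof}
Consider the gauges $\nu_s=(1-s)\|\cdot\|+s\nu$ for $s\in I$. Their differentials are homogeneous of degree zero, hence uniformly bounded. By Euler's identity, $(d\nu_s)_x(x)=\nu_s(x)\geq c\|x\|$ for some $c>0$.

Whitney's condition (b) holds at an isolated singular point~\cite{Whitney}. Thus, as $x\neq0$ tends to $0$ in $f^{-1}(0)$, there are vectors $v$ tangent to $f^{-1}(0)$ at $x$ with $\|v-x\|=o(\|x\|)$. For small $x$, we get $(d\nu_s)_x(v)>0$ for every $s$. So $f^{-1}(0)$ is transverse to all the spheres $\nu_s^{-1}(\eps)$, and varying $s$ gives the isotopy.
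\end{proof}

We view $\C^2$ as the chart $\{[w:1]\}$ of $\PP^2$. A gauge is \emph{adapted} to a compact set $A\subset\C^2$ if $\nu(zw,z)=|z|$ for all $w$ near $A$. Adapted gauges exist: interpolate between $|z|$ and $\|\cdot\|$ using a bump function on $\PP^2$. For such a gauge, the map $(w,\theta)\mapsto e^{i\theta}(w,1)$ identifies $A\times S^1$ with the part of $S_\nu$ lying over $A$.

Given $f=f_d+f_{d+1}+\cdots$, we write
\[
F(w,z):=z^{-d}f(zw,z)=\sum_{j\geq0}z^jf_{d+j}(w,1)
\]
for the equation of its strict transform. The function $\Phi(x):=\eps^{-d}f(\eps x)$ on $S_\nu$ satisfies
\begin{equation}\label{eq:Chart}
\Phi\big(e^{i\theta}(w,1)\big)=e^{id\theta}F(w,\eps e^{i\theta})\qquad\text{for }w\in A.
\end{equation}
As $\eps\to0$, the function $\Phi$ tends to $f_d|_{S_\nu}$ in the $C^1$ topology. By homogeneity, this limit is regular away from the circles over the singular points of the tangent cone.

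\subsection{The singular points of the tangent cone}\label{sub:Perturb}

Near these circles, we rely on the next lemma.

\begin{lemma}\label{lem:Perturb}
Let $q$ be holomorphic near a ball $B\subset\C^2$, suppose that $P=\{q=dq=0\}\cap B$ is finite, and let $c>0$. There is an $\eps_0>0$ with the following property. If $0<\eps<\eps_0$ and $u\colon B\times S^1\to\C$ is a smooth function such that
\[
|u|,\ \|d_wu\|\leq c^{-1}\ \text{ on }B\times S^1,\qquad |u|\geq c\ \text{ on }P\times S^1,
\]
then $q(w)+\eps u(w,\theta)$ is regular on $B\times S^1$.
\end{lemma}

\begin{proof}
Otherwise there are $\eps_m\to0$, functions $u_m$ as above, and zeros $(w_m,\theta_m)$ of $q+\eps_mu_m$ at which it is not a submersion. We may assume that $w_m\to p$, so that $q(p)=0$. Since $dq$ is complex linear, adding to it a real linear map of smaller norm yields a surjection onto $\C$. Hence $\|dq(w_m)\|\leq\eps_m/c$, and $p\in P$.

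For large $m$, it follows that $|u_m(w_m,\theta_m)|\geq c/2$, and so $|q(w_m)|\geq c\eps_m/2$. The \L ojasiewicz gradient inequality gives $\alpha\in(0,1)$ such that $\|dq\|\geq|q|^\alpha$ near $p$. Therefore $(c\eps_m/2)^\alpha\leq\eps_m/c$, which fails for large $m$.
\end{proof}

Two reduced plane curve germs are \emph{equisingular} if their branches can be matched so as to preserve characteristic exponents and intersection numbers. We need the following standard consequence of the theory of Zariski and Teissier; see~\cite{Teissier,Wall}.

\begin{lemma}\label{lem:Equisingular}
Let $g_0,g_1\colon(\C^2,0)\to(\C,0)$ define reduced equisingular germs. There is a smooth path $(g_\lambda)_{\lambda\in I}$ of holomorphic functions from $g_0$ to $g_1$, with $g_\lambda(0)=0$, and a $\rho>0$ such that for every $\lambda$:
\begin{enumerate}
\item $g_\lambda$ has no critical point $\xi$ with $0<\|\xi\|\leq\rho$;
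\item the restriction of $g_\lambda$ to each sphere $\|\xi\|=r$ with $0<r\leq\rho$ is regular.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose linear coordinates such that $x=0$ is tangent to neither germ. For $j=0,1$, choose Puiseux series $y_{a,j}(x)$ for the branches of $g_j$ so that the order of each difference $y_{a,j}-y_{b,j}$ is the contact exponent of the two branches. The series $(1-s)y_{a,0}+sy_{a,1}$ define a family of Weierstrass polynomials that is holomorphic in $s\in\C$. It has the characteristic exponents and contacts of $g_0$ for all but finitely many $s$. After multiplying by a holomorphic family of units, it equals $g_0$ at $s=0$ and $g_1$ at $s=1$.

Join $0$ to $1$ by a path that avoids the exceptional values. The Milnor number and the multiplicity are constant along this path. Constancy of the Milnor number prevents other critical points from approaching the origin, which gives (1). Constancy of both numbers implies the Whitney conditions~\cite{Teissier}, and hence a uniform Milnor radius, which gives (2).
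\end{proof}

\section{Jordan blocks of singularities built from sextics}\label{sec:Jordan}

For an isolated surface singularity $f$ with Milnor fibre $M_f$, let $J(f)$ be the number of Jordan blocks of size two and eigenvalue $\zeta$ of the monodromy on $H^2(M_f;\C)$. This section computes how $J$ varies among our examples. Subsection~\ref{sub:Examples} constructs the examples, Subsection~\ref{sub:Weight} expresses $J$ in terms of a resolution, and Subsection~\ref{sub:Count} carries out the computation.

The number $J(f)$ depends only on the homotopy type of $S^5\setminus K_f$. Indeed, $M_f$ is simply connected~\cite{Milnor}, so this complement has fundamental group $\Z$ and universal cover $M_f\times\R$. Its homotopy type thus determines the monodromy up to conjugacy and inversion. Inversion does not affect $J$, because the monodromy is real.

\subsection{Singularities with several infinitely near sextics}\label{sub:Examples}

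Fix $k\geq1$ and distinct points $p_1,\ldots,p_k\in\C^2$, and set $d=12k$.

\begin{definition}\label{def:Type}
Let $Q_1,\ldots,Q_k$ be forms of degree six in $(\xi,z)\in\C^2\times\C$. A polynomial $f=f_d+\cdots+f_{d+7}$ has \emph{type} $(Q_1,\ldots,Q_k)$ if
\begin{enumerate}
\item $F(p_i+\xi,z)=Q_i(\xi,z)+z^7+(\text{terms of order at least }8)$ for every $i$;
\item each binary form $Q_i(\xi,0)$ has six distinct roots;
\item the curve $\{f_d=0\}$ is reduced and is smooth away from $p_1,\ldots,p_k$.
\end{enumerate}
\end{definition}

Such an $f$ has an isolated critical point at the origin. By (3), its strict transform is smooth along the exceptional plane, away from the $p_i$. By (1) and (2), it has a superisolated, and hence isolated, singularity at each $p_i$.

\begin{lemma}\label{lem:Existence}
Every tuple of Zariski sextics is the type of some polynomial. If the types of $f$ and $f'$ agree outside the $i$-th entry, then $f$ and $f'$ are joined by a smooth path of polynomials, each of which has a type that agrees with theirs outside the $i$-th entry.
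\end{lemma}

\begin{proof}
Condition (1) prescribes the $(7-j)$-jet of $f_{d+j}(w,1)$ at each $p_i$. Polynomials of degree at most $8k-1$ realise arbitrary $7$-jets at $k$ points, so (1) can be arranged. Condition (2) holds because Zariski sextics are transverse to $z=0$. We may still add to $f_d$ any form of degree $d$ that vanishes to order eight at every $p_i$. Since $d\geq8k$, these forms have no other common zero. By Bertini's theorem, a generic choice satisfies (3).

For the second assertion, let $Q_i$ range over all sextic forms and keep the other entries fixed. The polynomials satisfying (1) then form a complex affine space. Conditions (2) and (3) say that, in the blow-up of $\PP^2$ at $p_1,\ldots,p_k$, the strict transform of $\{f_d=0\}$ is smooth and meets each exceptional curve transversally in six points. They therefore define a Zariski open subset, and such a subset is connected.
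\end{proof}

\subsection{The weight one part of the Milnor fibre}\label{sub:Weight}

Let $Z$ be a complex variety with an automorphism of finite order. Using the subscript $\zeta$ for the $\zeta$-eigenspace, we set
\[
e(Z):=\sum_j(-1)^j\dim\Gr^W_1H^j_c(Z;\C)_\zeta .
\]
This number is additive over invariant stratifications and vanishes if the automorphism is trivial. It does not change when the automorphism is inverted, or when $Z$ is divided by the sixth power of the automorphism. If $Z$ is smooth and projective, then $e(Z)=-\dim H^1(Z;\C)_\zeta$.

Next, let $g$ be an algebraic function on a smooth variety, and let $M_{g,x}$ be its Milnor fibre at a point $x\in g^{-1}(0)$. Using the semisimple part of the monodromy, we set
\[
e(g,x):=\sum_j(-1)^j\dim\Gr^W_1H^j(M_{g,x};\C)_\zeta .
\]
This is an invariant of the analytic germ. For an isolated surface singularity $f$, the weight filtration on $H^2(M_f;\C)_\zeta$ is the monodromy filtration centred at $2$~\cite{Steenbrink}. Jordan blocks of sizes one, two and three therefore contribute the weights $\{2\}$, $\{1,3\}$ and $\{0,2,4\}$, respectively. Hence
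\begin{equation}\label{eq:J}
J(f)=e(f,0).
\end{equation}

Let $\sigma$ be an embedded resolution of $g^{-1}(0)$. Denote the components of the total transform by $E_a$ and their multiplicities by $N_a$. For a non-empty set of indices $\mathcal A$, let $E_{\mathcal A}^\circ$ consist of the points that lie on $E_a$ exactly for $a\in\mathcal A$, and put $m_{\mathcal A}=\gcd_{a\in\mathcal A}N_a$. Near such a point, $g\circ\sigma=\upsilon\prod_{a\in\mathcal A}y_a^{N_a}$ with $\upsilon$ a unit. The equations $t^{m_{\mathcal A}}\upsilon=1$ define a cyclic cover $\widetilde E_{\mathcal A}^\circ\to E_{\mathcal A}^\circ$.

Denef and Loeser proved that the Hodge characteristic of $M_{g,x}$, with its monodromy action, equals that of
\[
\sum_{\mathcal A}(1-\mathbb L)^{|\mathcal A|-1}\big[\widetilde E^\circ_{\mathcal A}|_{\sigma^{-1}(x)}\big],
\]
where $\mathbb L$ is the class of the affine line; see~\cite[Theorem~4.2.1]{DL} and~\cite[Section~3.5]{DLsurvey}. Multiplication by $\mathbb L$ raises weights by two, and all weights are non-negative. Taking the part of weight one gives
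\begin{equation}\label{eq:DL}
e(g,x)=\sum_{\mathcal A}e\big(\widetilde E^\circ_{\mathcal A}|_{\sigma^{-1}(x)}\big).
\end{equation}
Strata contained in a component of multiplicity one contribute nothing to this sum.

\subsection{The computation of $J$}\label{sub:Count}

We begin with the only term that sees the position of the cusps.

\begin{lemma}\label{lem:Sextic}
Let $Q$ be a Zariski sextic, and let $\zeta$ act on $\{Q=1\}\subset\C^3$ by scalar multiplication. Then $e(\{Q=1\})=6-\delta(Q)$.
\end{lemma}

\begin{proof}
The surface $Z=\{t^6=Q\}\subset\PP^3$ is the union of $\{Q=1\}$ and a curve of fixed points. It has six singular points, each of the form $t^6=x^2+y^3$. In the minimal resolution $\widetilde Z$, each of them is replaced by an elliptic curve on which the automorphism has order six and a fixed point. Such a curve has $e=-1$. Hence $e(\{Q=1\})=e(\widetilde Z)+6$.

By a theorem of Zariski~\cite{Zariski31}, in the form given by Libgober~\cite{Libgober}, the characteristic polynomial of the automorphism on $H^1(\widetilde Z;\C)$ is $(t^2-t+1)^{\delta(Q)}$. Thus $e(\widetilde Z)=-\delta(Q)$.
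\end{proof}

The first item of the next proposition is due to Artal Bartolo~\cite{ArtalMemoir}. We prove it along the way to the second.

\begin{proposition}\label{prop:Jordan}
There are integers $c_0$ and $c_k$, independent of the Zariski sextics $Q,Q_1,\ldots,Q_k$, such that
\begin{enumerate}
\item $J(Q+z^7)=c_0-\delta(Q)$;
\item $J(f)=c_k-\sum_{i=1}^k\delta(Q_i)$ for every $f$ of type $(Q_1,\ldots,Q_k)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first record the contribution of a cusp. Suppose that $q(w)$ defines an ordinary cusp at $p$ and that $u(p,0)\neq0$. Taking $zu$ as a new coordinate turns the germ of $z^N(q+zu)$ at $(p,0)$ into a unit multiple of $z^N(x^2+y^3+z)$. This polynomial is weighted homogeneous, so the unit can be absorbed into the coordinates. The number $e_N:=e(z^N(q+zu),(p,0))$ therefore depends only on $N$.

For $Q+z^7$, blow up the origin. The exceptional plane has multiplicity six, and the total transform has normal crossings away from the six cusps. Complete this to a resolution using centres that lie over the cusps. By~\eqref{eq:DL}, the strata over each cusp contribute a total of $e_6$. The only other stratum that is not contained in the strict transform is $\PP^2\setminus\{Q=0\}$, and its cover is $\{Q=1\}$. By~\eqref{eq:J} and Lemma~\ref{lem:Sextic}, we obtain $J(Q+z^7)=6-\delta(Q)+6e_6$.

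Now let $f$ have type $(Q_1,\ldots,Q_k)$. Blow up the origin, and then the points $p_i$. This creates a divisor $E_0$ of multiplicity $d$ and planes $E_i$ of multiplicity $d+6$. Near $E_i$, the pull-back of $f$ is
\begin{align*}
&z^{d+6}\big(Q_i(w,1)+z+O(z^2)\big)&&\text{in the chart }\xi=zw,\\
&r^{d+6}s^d\big(Q_i(1,v,s)+O(r)\big)&&\text{in the chart }(\xi,z)=(r,rv,rs),
\end{align*}
and the third chart is like the second. So the total transform has normal crossings away from the $6k$ cusps, each of which contributes $e_{d+6}$. Three kinds of strata remain.

The open stratum of $E_i$ has cover $\{t^{d+6}Q_i(w,1)=1\}$. Its quotient by the sixth power of the automorphism is the part of $\{Q_i=1\}$ where $z\neq0$. Since $\gcd(d,d+6)=6$, the cover of the open stratum of $E_0\cap E_i$ is the part of $\{Q_i=1\}$ where $z=0$. Finally, the open stratum of $E_0$ has cover $\{f_d=1\}$. Consequently,
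\[
J(f)=e(\{f_d=1\})+\sum_{i=1}^k\big(6-\delta(Q_i)+6e_{d+6}\big).
\]

It remains to show that the first term does not depend on $f$. The strict transform of $\{f_d=0\}$ in $E_0$ is smooth, and its class is divisible by six. Let $T\to E_0$ be the six-fold cyclic cover branched along it. The smooth projective surface $T$ is the union of three sets: the quotient of $\{f_d=1\}$ by the sixth power of the automorphism, the ramification curve, and the smooth curves $\Gamma_i=\{t^6=Q_i(\xi,0)\}$. Thus
\[
e(\{f_d=1\})=-\dim H^1(T;\C)_\zeta+\sum_{i=1}^k\dim H^1(\Gamma_i;\C)_\zeta .
\]
Along the paths of Lemma~\ref{lem:Existence}, $T$ and the $\Gamma_i$ vary in smooth families of compact manifolds with an automorphism of order six. These dimensions are therefore constant. Any two polynomials whose types consist of Zariski sextics are joined by a chain of such paths, which finishes the proof.
\end{proof}

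\section{Surfaces and their concordances}\label{sec:Surfaces}

This section proves the statement on surfaces that is used in Section~\ref{sec:Main}. It is a relative form of results in~\cite{BSsurfaces,Sunukjian}, and a more general theory is developed in~\cite{Hellsten}. We give a short proof using the ambient spin surgery of~\cite{Kervaire,Sunukjian}. Subsection~\ref{sub:Spin} arranges the spin structures, and Subsection~\ref{sub:Surgery} performs the surgery. Throughout, $\Sigma$ is a compact connected oriented surface with non-empty boundary, so that $\Sigma\times I$ is a handlebody.

\subsection{Spin structures on the boundary of a product}\label{sub:Spin}

A spin structure on a closed oriented surface corresponds to a function $\qq$ on its first homology with $\Z_2$ coefficients, satisfying $\qq(x+y)=\qq(x)+\qq(y)+x\cdot y$~\cite{Johnson}. The spin surface bounds if and only if $\Arf(\qq)=0$. The structure extends over a given handlebody if and only if $\qq$ vanishes on the kernel of the map to the homology of that handlebody.

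\begin{lemma}\label{lem:Spin}
Suppose that $\partial(\Sigma\times I)$ carries a spin structure with vanishing Arf invariant. There is a diffeomorphism $\tau$ of $\partial(\Sigma\times I)$, supported in the interior of $\Sigma\times\{1\}$, such that the pull-back of the spin structure by $\tau$ extends over $\Sigma\times I$.
\end{lemma}

\begin{proof}
We use $\Z_2$ coefficients. Let $\Lambda$ be the kernel of $H_1(\partial(\Sigma\times I))\to H_1(\Sigma\times I)$. It is a Lagrangian, so $\qq|_\Lambda$ is linear. The subspace $H_1(\Sigma\times\{1\})$ is complementary to $\Lambda$, and is therefore dual to it under the intersection form. Hence there is a class $c\in H_1(\Sigma\times\{1\})$ such that $\qq(x)=x\cdot c$ for all $x\in\Lambda$. If $c=0$, take $\tau$ to be the identity.

Otherwise, consider the quadratic form $\qq'(x)=\qq(x)+x\cdot c$. It vanishes on a Lagrangian, so $\Arf(\qq')=0$. Since $\Arf(\qq')=\Arf(\qq)+\qq(c)$, we deduce that $\qq(c)=0$. As $\Sigma$ is connected, $c$ is represented by a simple closed curve in the interior of $\Sigma\times\{1\}$. Let $\tau$ be the Dehn twist along this curve. For $x\in\Lambda$, we have
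\[
\qq(\tau_*x)=\qq\big(x+(x\cdot c)c\big)=\qq(x)+(x\cdot c)\qq(c)+(x\cdot c)^2=0.\qedhere
\]
\end{proof}

\subsection{Ambient surgery}\label{sub:Surgery}

\begin{proposition}\label{prop:Surfaces}
Let $W$ be a compact simply connected spin $5$-manifold whose boundary is connected and has $H_2(\partial W;\Z)=0$. For every embedding $\varphi\colon\partial(\Sigma\times I)\to\partial W$, there is a diffeomorphism $\tau$ supported in the interior of $\Sigma\times\{1\}$ such that $\varphi\circ\tau$ extends to a proper embedding $\Sigma\times I\to W$.
\end{proposition}

\begin{proof}
The image of $\varphi$ is null-homologous, so it bounds a compact connected oriented $3$-manifold $Y\subset\partial W$~\cite[Chapter~VIII]{Kirby}. The normal bundle of $Y$ in $W$ is framed, and so $Y$ inherits a spin structure from $W$. The induced structure on $\partial Y$ has vanishing Arf invariant. By Lemma~\ref{lem:Spin}, after replacing $\varphi$ by $\varphi\circ\tau$, we may assume that it extends over $\Sigma\times I$.

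Since $\Omega_3^{\mathrm{spin}}=0$, there is a connected spin cobordism, relative to the boundary, from $Y$ to $\Sigma\times I$. Spin surgeries on circles trade its $1$-handles and $3$-handles for $2$-handles~\cite[Chapter~VII]{Kirby}. Thus $\Sigma\times I$ is obtained from $Y$, relative to the boundary, by surgery on a framed link $c_1\cup\cdots\cup c_m$ such that the spin structure extends over the trace. This last condition says that each framing induces the bounding spin structure on its circle.

As $W$ is simply connected and $5$-dimensional, the $c_j$ bound disjoint properly embedded discs $D_j\subset W$. The framing of $c_j$, together with the normal direction of $Y$ in $\partial W$, frames the normal bundle of $D_j$ along $c_j$. There are two homotopy classes of such framings, since $\pi_1(SO(3))=\Z_2$. The class that extends over $D_j$ is the one that induces the bounding spin structure on $c_j$. Our framing therefore extends.

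We obtain disjoint embedded handles $D_j\times D^2\subset W$ that meet $\partial W$ exactly in the framed neighbourhoods $c_j\times D^2\subset Y$. Replacing each $c_j\times D^2$ by $D_j\times\partial D^2$ turns $Y$ into an embedded copy of $\Sigma\times I$ with the required boundary. Pushing its interior off $\partial W$ makes the embedding proper.
\end{proof}

\section{Cobordant non-isotopic algebraic knots}\label{sec:Main}

We now prove the three theorems of the introduction. Subsection~\ref{sub:Criterion} establishes a local criterion for cobordism. Subsection~\ref{sub:SIS} applies it to superisolated singularities, and Subsection~\ref{sub:Families} applies it to the singularities of Definition~\ref{def:Type}. Subsection~\ref{sub:Finite} proves the finiteness statement.

\subsection{A local criterion for cobordism}\label{sub:Criterion}

Let $B\subset\C^2$ be a ball, and let $(F_\lambda(w,z))_{\lambda\in I}$ be a smooth family of functions that are holomorphic near $B\times\{0\}$. Set $q_\lambda=F_\lambda(\cdot,0)$ and $A_\lambda=q_\lambda^{-1}(0)\cap B$. We call the family \emph{admissible} if the following conditions hold:
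\begin{enumerate}
\item[(A1)] the restriction $q_\lambda|_{\partial B}$ is regular for every $\lambda$;
\item[(A2)] for $j=0,1$, the set $P_j=\{q_j=dq_j=0\}\cap B$ is finite, and $\partial_zF_j(p,0)\neq0$ for all $p\in P_j$;
\item[(A3)] the surfaces $A_0\setminus P_0$ and $A_1\setminus P_1$ are non-empty, connected and of the same genus;
\item[(A4)] there is a bijection $P_0\to P_1$ that matches equisingular germs of $A_0$ and $A_1$.
\end{enumerate}
Nothing is assumed about the singularities of $A_\lambda$ for $0<\lambda<1$.

\begin{proposition}\label{prop:Criterion}
For every admissible family, there is an $\eps_0>0$ with the following property. Let $0<\eps<\eps_0$, let $\iota\colon B\times S^1\to S^5$ be an embedding, and let $(\Phi_\lambda)_{\lambda\in I}$ be a smooth family of functions on $S^5$. Assume that every $\Phi_\lambda$ is regular outside the image of $\iota$, and that
\[
\Phi_\lambda(\iota(w,\theta))=\upsilon(\theta)\,F_\lambda(w,\eps e^{i\theta})
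\]
for a nowhere vanishing smooth function $\upsilon$. Then $\Phi_0$ and $\Phi_1$ are regular, and their zero sets are cobordant.
\end{proposition}

\begin{proof}
We start with some choices that depend only on the family $F_\lambda$. By (A1), there is a smaller concentric ball $B'\subset\Int B$ such that every $q_\lambda$ restricts to a regular function on every concentric sphere in $B\setminus\Int B'$. Choose a smooth function $\gamma\colon B\to I$ that vanishes near $B'$ and equals $1$ near $\partial B$.

Join the points of $P_0$ to the corresponding points of $P_1$ by smooth paths $p_1(\lambda),\ldots,p_m(\lambda)$ in $\Int B'$ that are pairwise distinct for every $\lambda$. By (A4) and Lemma~\ref{lem:Equisingular}, there are families $g_{i,\lambda}$ with $g_{i,j}(\xi)=q_j(p_i(j)+\xi)$ for $j=0,1$. Take $\rho$ as in that lemma, and so small that the balls $D_i(\lambda)$ of radius $\rho$ about the $p_i(\lambda)$ are disjoint and lie in $\Int B'$. Choose a smooth function $\beta\colon\C^2\to I$ that equals $1$ near $0$ and is supported in $\{\|\xi\|<\rho\}$. Set $\beta_\lambda(w)=\sum_i\beta(w-p_i(\lambda))$.

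Write $F_\lambda=q_\lambda+zu_\lambda$, and define
\[
G_\lambda(w,\theta):=q_\lambda(w)+\eps e^{i\theta}\big(\gamma(w)u_\lambda(w,\eps e^{i\theta})+\beta_\lambda(w)\big).
\]
This agrees with $F_\lambda(w,\eps e^{i\theta})$ near $\partial B\times S^1$. Replacing $\Phi_\lambda$ by $\upsilon G_\lambda$ on the image of $\iota$ therefore gives a smooth family $\Psi_\lambda$ on $S^5$. From now on, we suppress $\iota$ from the notation. All the smallness conditions on $\eps$ below depend only on the choices just made.

\begin{claim}\label{claim:Ends}
For $j=0,1$ and small $\eps$, the functions $\Phi_j$ and $\Psi_j$ are regular and have isotopic zero sets.
\end{claim}

\begin{proof}
By (A2), the numbers $u_j(p_i(j),0)$ are non-zero. We can thus choose smooth functions $a_i\colon I\to\C$ with $a_i(0)=a_i(1)=0$ such that $(1-s)u_j(p_i(j),0)+s+a_i(s)$ never vanishes. Consider
\[
u^s(w,\theta)=(1-s+s\gamma(w))\,u_j(w,\eps e^{i\theta})+s\beta_j(w)+\sum_ia_i(s)\beta(w-p_i(j)).
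\]
For small $\eps$, the functions $e^{i\theta}u^s$ satisfy the hypotheses of Lemma~\ref{lem:Perturb}, with a constant $c$ independent of $s$ and $\eps$. So $q_j+\eps e^{i\theta}u^s$ is a path of regular functions from $F_j(w,\eps e^{i\theta})$ to $G_j$. It is constant near $\partial B\times S^1$, and hence gives a path of regular functions from $\Phi_j$ to $\Psi_j$.
\end{proof}

We now assemble a cobordism between the zero sets of $\Psi_0$ and $\Psi_1$. Two kinds of pieces are given by equations:
\begin{align*}
X_{\mathrm{out}}&=\{(x,\lambda)\mid x\in S^5\setminus(\Int B'\times S^1),\ \Psi_\lambda(x)=0\},\\
X_i&=\{(p_i(\lambda)+\xi,\theta,\lambda)\mid \|\xi\|\leq\rho,\ g_{i,\lambda}(\xi)+\eps e^{i\theta}\beta(\xi)=0\}.
\end{align*}

\begin{claim}\label{claim:Bundles}
For small $\eps$, the projections of $X_{\mathrm{out}}$ and of the $X_i$ to $I$ are smooth fibre bundles whose fibres are compact $3$-manifolds with boundary.
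\end{claim}

\begin{proof}
By Ehresmann's theorem, it suffices to check for each $\lambda$ that the defining functions, and their restrictions to the boundary, are regular. Near $\partial B'\times S^1$ and $\partial D_i(\lambda)\times S^1$, these functions are $\upsilon q_\lambda$ and $g_{i,\lambda}$. The boundary condition therefore holds by the choice of $B'$ and $\rho$.

Outside $B\times S^1$, the function $\Psi_\lambda$ is regular by assumption. Over $B\setminus\Int B'$, the function $G_\lambda$ is $C^1$-close to the regular function $q_\lambda$. This settles the case of $X_{\mathrm{out}}$.

For $X_i$, fix an open ball about $0$ on which $\beta=1$. A zero in this ball has $g_{i,\lambda}(\xi)\neq0$, so $\xi\neq0$ and $dg_{i,\lambda}(\xi)\neq0$. Outside this ball, the defining function is $C^1$-close to the regular function $g_{i,\lambda}$.
\end{proof}

It remains to fill in the region $W\times S^1$, where
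\[
W=\bigcup_{\lambda\in I}V_\lambda\times\{\lambda\},\qquad V_\lambda=B'\setminus\bigcup_i\Int D_i(\lambda).
\]
The manifold $W\cong V_0\times I$ is simply connected and parallelisable. Its boundary is the double of $V_0$, which is a connected sum of $m$ copies of $S^1\times S^3$. Hence $W$ satisfies the hypotheses of Proposition~\ref{prop:Surfaces}.

For $j=0,1$, put $\Sigma_j=A_j\cap V_j$. The zero set of $\Psi_j$ meets $V_j\times S^1$ in $\Sigma_j\times S^1$. The surface $A_j\setminus P_j$ is obtained from $\Sigma_j$ by attaching collars. By (A3), $\Sigma_0$ and $\Sigma_1$ are therefore connected and have the same genus. Their boundaries are non-empty, since $\C^2$ contains no compact complex curve.

Let $L_\lambda\subset\partial V_\lambda$ be the oriented link cut out by $q_\lambda$ on $\partial B'$ and by $g_{i,\lambda}$ on $\partial D_i(\lambda)$. These links form an isotopy from $\partial\Sigma_0$ to $\partial\Sigma_1$. By the classification of surfaces, the resulting diffeomorphism of boundaries extends to an orientation-preserving diffeomorphism $\Sigma_0\to\Sigma_1$. We obtain an embedding $\varphi\colon\partial(\Sigma_0\times I)\to\partial W$ with image
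\[
\Sigma_0\times\{0\}\ \cup\ \bigcup_\lambda L_\lambda\times\{\lambda\}\ \cup\ \Sigma_1\times\{1\},
\]
which preserves the $I$-coordinate on $\partial\Sigma_0\times I$. By Proposition~\ref{prop:Surfaces}, this closed surface bounds a properly embedded copy $H\subset W$ of $\Sigma_0\times I$, whose parametrisation agrees with $\varphi$ on $\partial\Sigma_0\times I$.

By uniqueness of collars, we may assume that near $\bigcup_\lambda\partial V_\lambda\times\{\lambda\}$, the manifold $H$ coincides with the zero sets of the $q_\lambda$ and the $g_{i,\lambda}$, and that its parametrisation preserves the $I$-coordinate there. Then
\[
X:=X_{\mathrm{out}}\ \cup\ (H\times S^1)\ \cup\ X_1\cup\cdots\cup X_m
\]
is a smooth submanifold of $S^5\times I$. The orientations of the pieces match along the tori $L_\lambda\times S^1$, and $\partial X=-\Psi_0^{-1}(0)\times\{0\}\sqcup\Psi_1^{-1}(0)\times\{1\}$.

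Finally, we check that $X$ is a product. The $I$-direction of $H\times S^1\cong\Sigma_0\times S^1\times I$ is a vector field that lifts $\partial/\partial\lambda$ near the gluing locus and is tangent to that locus. By Claim~\ref{claim:Bundles}, it extends over $X_{\mathrm{out}}$ and the $X_i$ as a lift of $\partial/\partial\lambda$. Its flow identifies $X$ with $\Psi_0^{-1}(0)\times I$. Together with Claim~\ref{claim:Ends}, this proves the proposition.
\end{proof}

The admissible families that we use all come from projective curves.

\begin{lemma}\label{lem:Admissible}
Let $(q_\lambda)_{\lambda\in I}$ be a smooth family of polynomials of degree $d$ on $\C^2$ whose leading forms have $d$ distinct roots. Assume that the projective curves defined by $q_0$ and $q_1$ are irreducible, and that there is a bijection between their singular points that matches equisingular germs. Then every sufficiently large ball $B$ about the origin contains the singular points of all the projective curves $\{q_\lambda=0\}$ in its interior, and satisfies \textup{(A1)}, \textup{(A3)} and \textup{(A4)}.
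\end{lemma}

\begin{proof}
The curves are smooth along the line at infinity and transverse to it. As $r\to\infty$, the functions $r^{-d}q_\lambda(r\,\cdot)$ on the unit sphere tend to the leading forms in the $C^1$ topology, uniformly in $\lambda$. These limits are regular. So every $q_\lambda$ restricts to a regular function on every large sphere. This gives the first assertion, (A1) and (A4).

For $j=0,1$, the surface $A_j\setminus P_j$ is obtained from the normalisation of an irreducible curve by removing $d$ open discs and finitely many points. It is thus connected. By the genus formula, its genus is determined by $d$ and the equisingularity types.
\end{proof}

\subsection{Superisolated singularities}\label{sub:SIS}

\begin{proof}[Proof of Theorem~\ref{thm:Classification}]
The implication $(1)\Rightarrow(2)$ follows from the definition of cobordism.

The implication $(2)\Rightarrow(3)$ is well known, and we recall the reason. Blowing up the origin resolves a superisolated singularity. The exceptional curve is the tangent cone, with the same singular germs as in $\PP^2$ and with self-intersection $-d\leq-2$~\cite{Luengo}. This is therefore the minimal resolution. By Neumann's theorem~\cite{Neumann}, the oriented link determines the weighted graph of the minimal good resolution. Contracting $(-1)$-curves in this graph recovers $d$ and the embedded resolution graphs of the singular points of the tangent cone.

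We prove $(3)\Rightarrow(1)$. After a unitary change of coordinates, the line $z=0$ is transverse to both tangent cones. The restriction of $(1-a)f_d+af'_d$ to this line has $d$ distinct roots for all but finitely many $a\in\C$. Choose a smooth path $a(\lambda)$ from $0$ to $1$ that avoids these values. Set
\[
f^\lambda=(1-a(\lambda))f+a(\lambda)f',\qquad F_\lambda(w,z)=z^{-d}f^\lambda(zw,z).
\]
Choose $B$ as in Lemma~\ref{lem:Admissible}. Since $\partial_zF_j(w,0)=f^j_{d+1}(w,1)$, condition (A2) holds because $f$ and $f'$ are superisolated. The family $F_\lambda$ is thus admissible.

Choose a gauge $\nu$ adapted to $B$, and consider $\Phi_\lambda(x)=\eps^{-d}f^\lambda(\eps x)$ on $S_\nu$. On the compact set $S_\nu\setminus(\Int B\times S^1)$, these functions converge in the $C^1$ topology to the regular functions $f^\lambda_d$, uniformly in $\lambda$. For small $\eps$, they are therefore regular on that set. By~\eqref{eq:Chart}, Proposition~\ref{prop:Criterion} applies and shows that the zero sets of $\Phi_0$ and $\Phi_1$ are cobordant. By Lemma~\ref{lem:Gauge}, these zero sets are isotopic to $K_f$ and $K_{f'}$.
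\end{proof}

\subsection{Arbitrarily large families}\label{sub:Families}

For the singularities of Definition~\ref{def:Type}, we apply the same criterion one blow-up further down.

\begin{proposition}\label{prop:Exchange}
If the types of $f$ and $f'$ both consist of $k$ Zariski sextics, then $K_f$ and $K_{f'}$ are cobordant.
\end{proposition}

\begin{proof}
By the existence part of Lemma~\ref{lem:Existence}, it suffices to treat the case in which the types agree outside one entry, say the first. Let $f^\lambda$ be a path as in that lemma. Write $(Q_{1,\lambda},\ldots,Q_{k,\lambda})$ for its type, so that $Q_{i,\lambda}$ is independent of $\lambda$ when $i\neq1$. Set $F_\lambda(w,z)=z^{-d}f^\lambda(zw,z)$. By Definition~\ref{def:Type}(1), the functions
\begin{equation}\label{eq:Second}
F_{i,\lambda}(w,z):=z^{-6}F_\lambda(p_i+zw,z)=Q_{i,\lambda}(w,1)+z+O(z^2)
\end{equation}
are polynomials.

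\begin{claim}\label{claim:Neck}
If $R$ is large and $\rho$ is small, then $d_\xi F_\lambda(p_i+\xi,z)\neq0$ for all $i$ and $\lambda$, whenever $0<R|z|\leq\|\xi\|\leq\rho$.
\end{claim}

\begin{proof}
The binary forms $b_{i,\lambda}(\xi)=Q_{i,\lambda}(\xi,0)$ have distinct roots. So there is a $c>0$ such that $\|db_{i,\lambda}(\xi)\|\geq c\|\xi\|^5$ for all $i$ and $\lambda$. Every monomial of $F_\lambda(p_i+\xi,z)-b_{i,\lambda}(\xi)$ either has degree six and is divisible by $z$, or has degree at least seven. For $R\geq1\geq\rho$, the $\xi$-derivative of this difference is therefore at most $C(R^{-1}+\rho)\|\xi\|^5$ on the given region, where $C$ depends only on the path. It suffices to take $C(R^{-1}+\rho)<c$.
\end{proof}

Fix such $R$ and $\rho$. We may assume that the balls of radius $\rho$ about the $p_i$ are disjoint. We may also assume that the ball $B$ of radius $R$ about the origin satisfies the conclusion of Lemma~\ref{lem:Admissible} for the family $Q_{1,\lambda}(w,1)$. By~\eqref{eq:Second}, the family $F_{1,\lambda}$ is then admissible.

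Choose a gauge $\nu$ adapted to the union of the balls of radius $\rho$ about the $p_i$. Consider $\Phi_\lambda(x)=\eps^{-d}f^\lambda(\eps x)$ on $S_\nu$. For $\eps<\rho/R$, the maps
\[
\iota_i\colon B\times S^1\to S_\nu,\qquad\iota_i(w,\theta)=e^{i\theta}(p_i+\eps e^{i\theta}w,1)
\]
are embeddings with disjoint images. The image of $\iota_i$ is the part of $S_\nu$ over the ball of radius $R\eps$ about $p_i$. By~\eqref{eq:Chart} and~\eqref{eq:Second},
\[
\Phi_\lambda(\iota_i(w,\theta))=\eps^6e^{i(d+6)\theta}F_{i,\lambda}(w,\eps e^{i\theta}).
\]
For small $\eps$, every $\Phi_\lambda$ is regular outside the image of $\iota_1$. Indeed, this complement is covered by three kinds of regions.
\begin{enumerate}
\item On the image of $\iota_i$ with $i\neq1$, regularity follows from~\eqref{eq:Second} and Lemma~\ref{lem:Perturb}. The lemma applies uniformly in $\lambda$, because $Q_{i,\lambda}$ does not vary.
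\item Over the shell $R\eps\leq\|\xi\|\leq\rho$ about $p_i$, regularity follows from~\eqref{eq:Chart} and Claim~\ref{claim:Neck}.
\item Over the complement of the open balls of radius $\rho$, the function $\Phi_\lambda$ is $C^1$-close to $f_d^\lambda$, which is regular there by Definition~\ref{def:Type}(3).
\end{enumerate}
The constant $\eps_0$ of Proposition~\ref{prop:Criterion} does not depend on the embedding, so we may apply that proposition with $\iota=\iota_1$. Lemma~\ref{lem:Gauge} identifies the two ends of the resulting cobordism with $K_f$ and $K_{f'}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
The singularities $Q+z^7$ and $Q'+z^7$ are superisolated, and their tangent cones are irreducible sextics with six cusps. Their knots are cobordant by Theorem~\ref{thm:Classification}. They have different values of $J$ by Proposition~\ref{prop:Jordan}(1). Since $J$ is a homotopy invariant of the complement, the first item follows.

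For the second item, use Lemma~\ref{lem:Existence} to choose, for each $j=0,\ldots,k$, a polynomial whose type consists of $j$ Zariski sextics with $\delta=1$ and $k-j$ Zariski sextics with $\delta=0$. By Proposition~\ref{prop:Exchange}, the $k+1$ resulting knots are pairwise cobordant. By Proposition~\ref{prop:Jordan}(2), their values of $J$ are the distinct integers $c_k-j$.
\end{proof}

\subsection{Finiteness}\label{sub:Finite}

\begin{proof}[Proof of Theorem~\ref{thm:Finite}]
Let $X$ be a cobordism from $K_f$ to $K_{f'}$. Cap off its ends with the Milnor fibres, viewed as Seifert manifolds in $S^5\times\{0\}$ and $S^5\times\{1\}$. The result is a closed oriented $4$-manifold embedded in $S^5\times\R\subset\R^6$. Its normal bundle is trivial, so its signature vanishes. Since $X$ is a product, Novikov additivity gives $\operatorname{sign}(M_f)=\operatorname{sign}(M_{f'})$.

Let $\kappa$ be the canonical cycle of the minimal good resolution of $f^{-1}(0)$. Let $s$ be the number of components of the exceptional curve, and let $b$ be its first Betti number. The formulas of Laufer~\cite{Laufer} and Durfee~\cite{DurfeeSignature} relate the Milnor number $\mu$, the geometric genus $p_g$ and the signature:
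\[
\mu=12p_g+\kappa^2+s-b,\qquad\operatorname{sign}(M_f)=-8p_g-\kappa^2-s.
\]
The numbers $\kappa^2$, $s$ and $b$ are read off from the resolution graph, which is determined by the oriented link~\cite{Neumann}. The second formula therefore shows that $f$ and $f'$ have the same $p_g$. The first then shows that they have the same $\mu$.

It remains to see that only finitely many knots have a given Milnor number $\mu$. By finite determinacy, each of them is the knot of a polynomial of degree at most $\mu+1$. Consider the pairs $(f,\eps)$ such that $f$ is a polynomial of degree at most $\mu+1$, $f(0)=0$, $\eps>0$, and $f$ restricts to a regular function on every sphere about the origin of radius $r\in(0,\eps]$. By the Tarski--Seidenberg theorem, these pairs form a semialgebraic set, which has finitely many connected components. Since regularity is an open condition, the isotopy class of $f^{-1}(0)\cap\{\|x\|=\eps\}$ is constant on each component.
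\end{proof}

\end{document}
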